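\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\precsim}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\sP}{\mathsf P}
\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}
\newcommand{\up}{\underline p}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

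\title[Quasistatic Coulomb friction of arbitrary size]{Fractional Obstacle Problems and Quasistatic Coulomb Friction of Arbitrary Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global existence for the quasistatic Signorini problem with local Coulomb friction between two bodies of the same isotropic elastic material, in every dimension and for every friction coefficient. The contact surface is an arbitrary smooth hypersurface, and cracks and faults are included. The result extends to all pairs of materials whose Dundurs parameter $\beta$ vanishes, to small measurable perturbations of these, and to nearly incompressible bodies on a rigid obstacle. Solutions have bounded variation in the energy space and may jump. Earlier existence theorems for the continuum problem require small friction. The main step is a uniform bound on the length of all time-discrete trajectories. It is proved by induction on the capacity of the contact set of an obstacle problem in $H^{1/2}$.
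\end{abstract}

\maketitle

\section{Introduction and main results}

Positivity gives compactness in negative Sobolev spaces. This is the content of the lemma of Murat \cite{Mu} and Brezis \cite{Br}. Antil, Rautenberg and Schikorra \cite{ARS} carried the lemma over to fractional order. They used it to solve quasi-variational inequalities whose obstacle depends on the unknown through a map that improves integrability.

The classical quasi-variational inequality in fractional Sobolev spaces has no such gain. It is the problem of elastic contact with Coulomb friction, posed by Duvaut and Lions \cite{DL}. The contact pressure $p$ is a nonnegative element of $H^{-1/2}$, and $p$ itself is the bound on the tangential force $t$. If $w$ is the gap between the bodies, $v$ their relative tangential displacement and $f$ the friction coefficient, the contact conditions are
\begin{equation}\label{eq:strong}
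w\ge0,\quad p\ge0,\quad pw=0,\qquad |t|\le fp,\quad t\cdot\dot v+fp\,|\dot v|=0 .
\end{equation}
In the quasistatic problem the bodies are in elastic equilibrium at each instant, under a load that changes with time.

A single time step of this problem was solved for small $f$ by Ne\v cas, Jaru\v sek and Haslinger \cite{NJH}, see also \cite{EJK}. Ballard and Iurlano \cite{BI1} solved it for every $f$ in plane isotropic elasticity. For the evolution, Andersson \cite{An} and Rocca and Cocu \cite{RC} proved existence for small $f$. In two dimensions the best result known to us is \cite{BI2}, which gives absolutely continuous solutions under a less restrictive bound on $f$.

These theorems use the bound on $f$ to control each increment of the solution by the increment of the load. For large $f$ such a control fails, and a smooth load can force a jump \cite{Kl,BI2}. Solutions with jumps have been constructed for a model with two degrees of freedom \cite{GMM}. We know of no general existence theorem for the continuum problem in this regime.

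We prove one here. Let two bodies $\Omega_\pm\subset\R^N$, $N\ge2$, meet along a smooth hypersurface $\Gamma$. The setting and the notion of solution are given in Section~\ref{s:prelim}. Neither law in \eqref{eq:strong} is regularized.

\begin{theorem}\label{th:two}
Let the elasticity tensor $\mathbb C_0$ be isotropic, with Lam\'e moduli $\lambda_\pm,\mu_\pm$ that are smooth on $\overline{\Omega}_\pm$ and satisfy
\begin{equation}\label{eq:dundurs}
\lambda_++\mu_+=\lambda_-+\mu_-\qquad\text{on }\Gamma .
\end{equation}
Let $f\ge0$ be any Lipschitz function. Then for every gap $\psi$, every continuous load $\ell:[0,T]\to V^*$ of bounded variation and every initial equilibrium $(u_0,p_0)$, there is a quasistatic evolution. It satisfies
\begin{equation}\label{eq:main}
\Var(u;V)\le C\big(\|u_0\|_V+\|\ell(0)\|_{V^*}+\Var(\ell;V^*)\big).
\end{equation}
The same holds for every measurable, possibly anisotropic, tensor $\mathbb C$ with $\|\mathbb C-\mathbb C_0\|_{L^\infty}\le\eps_*$. The constants $C$ and $\eps_*>0$ depend only on the geometry, $\mathbb C_0$ and $f$.
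\end{theorem}

Condition \eqref{eq:dundurs} says that the Dundurs parameter $\beta$ vanishes. It always holds for two bodies of the same material, and for a crack or fault inside a smooth isotropic medium. It removes the coupling between slip and pressure only at leading order. The coupling through curvature and through the rest of the structure remains, and $f$ is not assumed small compared with it. For a rigid obstacle we obtain the following.

\begin{theorem}\label{th:rigid}
Let $\Omega_-$ be replaced by a rigid obstacle, and suppose that the potential contact zone $\Gamma_C$ is not all of $\Gamma$. For every constant $\mu>0$ and every Lipschitz $f\ge0$ there is $\lambda_0$ with the following property. If $\Omega_+$ has constant Lam\'e moduli $\mu$ and $\lambda\ge\lambda_0$, then a quasistatic evolution satisfying \eqref{eq:main} exists for all data as in Theorem~\ref{th:two}.
\end{theorem}

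The difficulty is that the energy balance controls only $\int fp|\dot v|$, so it says little about slip under low pressure. We use the fact that, under \eqref{eq:dundurs}, the pressure is the multiplier of a fractional obstacle problem with a source of lower order. The comparison principle gives a lower envelope for the pressure on any time interval, and with it an energy inequality at the scale of the motion on that interval. We then compare different scales through a capacity of the set that carries the envelope. Where this capacity hardly changes, the motion at the finer scale is controlled by the dissipation at the coarser one. It can change by a fixed amount only boundedly many times.

This induction was suggested by the known bounds on the length of sequences of relaxed projections onto finitely many subspaces, see \cite{GT}. Capacity takes the place of the number of subspaces. The reparametrization of time by arclength is taken from \cite{GMM,MR}.

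Section~\ref{s:prelim} contains the definitions and an abstract form of the result, Theorem~\ref{th:abstract}. Section~\ref{s:obstacle} treats the obstacle problem, and Section~\ref{s:length} the length of discrete trajectories. We prove Theorem~\ref{th:abstract} in Section~\ref{s:existence} and apply it to elasticity in Section~\ref{s:elasticity}.

\section{Notation and Preliminaries}\label{s:prelim}

The action of a functional $p$ on $z$ is written $p[z]$. We write $A\aleq B$ for $A\le CB$. In Sections~\ref{s:obstacle} and \ref{s:length} the constants depend only on the space $\F$ and the number $M$ of Theorem~\ref{th:abstract}, unless a subscript shows a further dependence.

\subsection{The contact problem}
Let $\Omega_\pm$ be disjoint bounded Lipschitz domains. Let $\Gamma$ be a $C^\infty$ hypersurface that is relatively open in both boundaries, with unit normal $\nu$ pointing into $\Omega_+$. Contact may occur on a compact set $\Gamma_C\subset\Gamma$. The bodies are welded along a measurable set $\Gamma_W\subset\partial\Omega_+\cap\partial\Omega_-$, which may be empty. They are clamped on a part $\Gamma_D$ of their boundaries that is disjoint from $\Gamma$. For a crack, $\Gamma_W$ is the part of the interface outside the crack.

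With $\jump\varphi=\varphi_+-\varphi_-$ and $e(\varphi)$ the symmetric gradient, put
\begin{gather*}
V=\{\varphi\in H^1(\Omega_+\cup\Omega_-;\R^N):\ \varphi=0\text{ on }\Gamma_D,\ \jump\varphi=0\text{ on }\Gamma_W\},\\
a(u,\varphi)=\int \mathbb C e(u):e(\varphi).
\end{gather*}
Elasticity tensors are bounded, symmetric and uniformly positive. We assume that $V$ contains no nonzero piecewise rigid motion, so that $a$ is an equivalent inner product by Korn's inequality. For a rigid obstacle we omit $\Omega_-$ and set $\varphi_-=0$ and $\Gamma_W=\emptyset$.

Fix smooth relatively open sets with $\Gamma_C\subset\Gamma_1\Subset\Gamma_2\Subset\Gamma$. Fix $\eta\in C_c^\infty(\R^N)$, equal to $1$ near $\Gamma_C$, whose support meets $\partial\Omega_\pm$ only in $\Gamma_1$. Set $X=\Gamma_2$, $X_C=\Gamma_C$ and
\begin{gather*}
\F=\{z\in H^{1/2}(\Gamma_2):\ z=0\text{ a.e. outside }\Gamma_1\setminus\Gamma_W\},\\
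\sw\varphi=\eta\,\jump\varphi\cdot\nu,\qquad
\sv\varphi=f\eta\,\big(\jump\varphi-(\jump\varphi\cdot\nu)\nu\big).
\end{gather*}
The friction coefficient is thus included in $\sv$. The gap in the reference configuration is any $\psi\in\F$. Let
\[
\F_+=\{z\in\F: z\ge0\text{ a.e. on }X_C\},\qquad
\cP=\{p\in\F^*: p[z]\ge0\text{ for all }z\in\F_+\}.
\]
So $\cP$ is the cone of nonnegative distributions of finite energy carried by $X_C$. We write $p'\le p$ if $p-p'\in\cP$, and
\[
j(p,\varphi)=p\big[\,|\sv\varphi|\,\big].
\]

\begin{definition}\label{d:eq}
A pair $(u,p)\in V\times\cP$ is an \emph{equilibrium} for $\ell\in V^*$ if $w=\psi+\sw u$ satisfies $w\in\F_+$ and $p[w]=0$, and if the friction force
\[
t[\varphi]:=a(u,\varphi)-\ell[\varphi]-p[\sw\varphi]
\]
satisfies $|t[\varphi]|\le j(p,\varphi)$ for all $\varphi\in V$.
\end{definition}

\begin{definition}\label{d:ev}
A \emph{quasistatic evolution} from $(u_0,p_0)$ consists of a continuous nondecreasing surjection $s:[0,1]\to[0,T]$ and a right-continuous map $(u,p):[0,1]\to V\times\F^*$ of bounded variation, starting at $(u_0,p_0)$, such that
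\begin{enumerate}[(i)]
\item $(u(\sigma),p(\sigma))$ is an equilibrium for $\ell(s(\sigma))$, for every $\sigma$;
\item $t(\sigma)[u'(\sigma)]+j(p(\sigma),u'(\sigma))=0$ for $|du|$-a.e.\ $\sigma$, where $u'=du/|du|$.
\end{enumerate}
\end{definition}

This is the formulation of \eqref{eq:strong} by differential measures, compare \cite{BI2}. Condition (ii) applies to the jumps as well: each jump satisfies Coulomb's law with the forces that act after it. The change of time $s$ does not alter the loading path. It allows the load to pause while an instability runs its course.

\subsection{An abstract form of the result}
Only the following structure is used until Section~\ref{s:elasticity}.

\begin{enumerate}
\item[(F)] $X$ is a finite measure space and $X_C\subset X$ is measurable. The space $\F$ is a separable Hilbert space with inner product $\E$. It embeds compactly in $L^2(X)$, and continuously in $L^q(X)$ for some $q\in(2,\infty)$. For $z\in\F^m$ and any $m$, the Euclidean length $|z|$ belongs to $\F$, and $\|\,|z|\,\|\le\|z\|$.
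\end{enumerate}

Let $\Lambda:\F\to\F^*$ be the Riesz isomorphism. The restriction $\G:L^2\to\F$ of $\Lambda^{-1}$ is compact. We note three consequences of (F). First, $\E(z,z^+)\ge\|z^+\|^2$. Second, $z_k\rightharpoonup0$ implies $|z_k|\rightharpoonup0$. Third, $z\mapsto p[|z|]$ is a continuous seminorm for each $p\in\cP$.

Let $(V,a)$ be a Hilbert space, and let $\sv:V\to\F^N$ and $\sw:V\to\F$ be bounded and linear. We assume:
\begin{enumerate}
\item[(A1)] For every $z\in\F$ there is $\varphi\in V$ with $\sw\varphi=z$ on $X_C$.
\item[(A2)] There are bounded linear maps $\K:V\to L^q$ and $\B:V\to\F$ with the following property. If $y\in V$ and $p\in\cP$ satisfy $a(y,\varphi)=p[\sw\varphi]$ for all $\varphi\in\ker\sv$, then
\[
p=\Lambda(\sw y+\B y)-\K y .
\]
\end{enumerate}

Definitions~\ref{d:eq} and \ref{d:ev} make sense in this setting. We represent the load by $U(s)\in V$, where $a(U(s),\cdot)=\ell(s)$.

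Given $0=s_0<\dots<s_I=T$, the \emph{incremental scheme} starts from $(u^0,p^0)=(u_0,p_0)$ and asks for equilibria $(u^i,p^i)$ for $\ell(s_i)$ such that
\begin{equation}\label{eq:scheme}
t^i[\Delta u^i]+j(p^i,\Delta u^i)=0,\qquad \Delta u^i=u^i-u^{i-1}.
\end{equation}

\begin{theorem}\label{th:abstract}
Assume \textup{(F)}. For every $M\ge1$ there are $\beta_0>0$ and $C$ such that the following holds whenever \textup{(A1)} and \textup{(A2)} are satisfied with $\|\sv\|,\|\sw\|,\|\K\|\le M$ and $\|\B\|\le\beta_0$. Let $U$ be continuous and of bounded variation, and let $(u_0,p_0)$ be an equilibrium for $\ell(0)$.
\begin{enumerate}[$(a)$]
\item The incremental scheme is solvable for every partition.
\item Each of its solutions satisfies $\sum_i\|\Delta u^i\|\le C\big(\|u_0-U(0)\|+\Var U\big)$.
\item There is a quasistatic evolution from $(u_0,p_0)$, and $\Var u$ obeys the same bound.
\end{enumerate}
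\end{theorem}

\section{The Obstacle Problem and Capacity}\label{s:obstacle}

For $\chi\in\F$ and $g\in L^2$, let $w$ be the projection of $\chi+\G g$ onto the cone $\F_+$, and put
\[
\sP(\chi,g)=\Lambda(w-\chi)-g .
\]
The pair $w$, $p=\sP(\chi,g)$ is characterized by this equation together with $w\in\F_+$, $p\in\cP$ and $p[w]=0$. Since $-\Lambda^{-1}p$ is the projection of $\chi+\G g$ onto the polar cone,
\begin{equation}\label{eq:lip}
\|\sP(\chi,g)-\sP(\chi',g')\|\le\|\chi-\chi'+\G(g-g')\| .
\end{equation}
We need the classical comparison principle in the following form.

\begin{lemma}\label{la:comparison}
Fix $\chi$ and let $g\le g'$. The corresponding solutions satisfy $w\le w'$ and $p'\le p$.
\end{lemma}

\begin{proof}
Let $z=(w-w')^+$. On $X_C$ we have $0\le z\le w$, so $p[z]=0$. Hence
\[
\|z\|^2\le\E(w-w',z)=-p'[z]+\int(g-g')z\le0 .
\]
Thus $e=w'-w\ge0$, and $p-p'=g'-g-\Lambda e$.

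Both pressures annihilate functions that vanish on $X_C$. So it suffices to prove $(p-p')[z]\ge0$ when $z\ge0$ on all of $X$. For $n\ge1$ let $\zeta=(z-ne)^+$. On $X_C$ we have $0\le z-\zeta\le nw'$, so $p'[z-\zeta]=0\le p[z-\zeta]$. Therefore
\[
(p-p')[z]\ge-\E(e,\zeta)=\frac{\E(z-ne,\zeta)-\E(z,\zeta)}n
\ge\frac{\|\zeta\|^2-\|z\|\|\zeta\|}n\ge-\frac{\|z\|^2}{4n}.
\]
Now let $n\to\infty$.
\end{proof}

For $p\in\cP$ let $Z_p=\{z\in\F:p[|z|]=0\}$. This is a closed subspace. Let $\Pi_p$ be the orthogonal projection onto $Z_p^\perp$. One should think of $\Pi_pz$ as the harmonic extension of $z$ from the set that carries $p$. We have
\begin{equation}\label{eq:positive}
z\ge0\quad\Longrightarrow\quad\Pi_pz\ge0 .
\end{equation}
Indeed, $\Pi_pz$ is the unique element of least norm in $z+Z_p$. The function $|\Pi_pz|$ has no larger norm, and it lies in $z+Z_p$ because $\big||\Pi_pz|-z\big|\le|\Pi_pz-z|$.

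Fix an orthonormal basis $(e_n)_{n\ge1}$ of $\F$. As our capacity we use
\[
\kappa(p)=\sum_n2^{-n}\|\Pi_pe_n\|^2\in[0,1].
\]
If $0\le p_2\le p_1$, then $Z_{p_1}\subset Z_{p_2}$. So $R=\Pi_{p_1}-\Pi_{p_2}$ is an orthogonal projection, and
\[
\kappa(p_1)-\kappa(p_2)=\sum_n2^{-n}\|Re_n\|^2\ge0 .
\]
Since $\G$ is compact, for every $\omega>0$ there is $\delta>0$ such that, for all such pairs,
\begin{equation}\label{eq:smallcap}
\kappa(p_1)-\kappa(p_2)\le\delta\quad\Longrightarrow\quad\|R\G\|_{L^2\to\F}\le\omega .
\end{equation}

The next proposition says that, on a range of sources where the capacity is nearly constant, every change of pressure is essentially dominated by a single one.

\begin{proposition}\label{pr:capacity}
For every $\eps>0$ there are $\delta(\eps)>0$ and $C_\eps$ with the following property. Let $g_1\le g\le g_2$, let $b>0$ be a constant with $g_1\le g_2-b$, and assume
\[
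\kappa(\sP(\chi,g_1))\le\kappa(\sP(\chi,g_2))+\delta(\eps).
\]
Put $\pi=b^{-1}\big(\sP(\chi,g_2-b)-\sP(\chi,g_2)\big)$. Then for all $z\in\F$ with $z\ge0$,
\[
\big(\sP(\chi,g_1)-\sP(\chi,g)\big)[z]\le\|g-g_1\|_{L^2}\big(\eps\|z\|+C_\eps\,\pi[z]\big).
\]
\end{proposition}

\begin{proof}
Write $p_i=\sP(\chi,g_i)$, $\Pi_i=\Pi_{p_i}$ and $R=\Pi_1-\Pi_2$. By \eqref{eq:smallcap} we may assume $\|R\G\|\le\omega$, with $\omega$ to be chosen.

Take any two sources with $g_1\le\tilde g\le\tilde g+h\le g_2$. Let
\[
\mathfrak m=\sP(\chi,\tilde g)-\sP(\chi,\tilde g+h),\qquad \zeta=\Lambda^{-1}\mathfrak m,\qquad e=\G h-\zeta .
\]
Then $e$ is the difference of the two solutions $w$. By Lemma~\ref{la:comparison} we have $0\le\mathfrak m\le p_1$, and so $\Pi_1\zeta=\zeta$. Also $e\ge0$, and on $X_C$ the function $e$ lies below the solution with source $\tilde g+h$. That solution is annihilated by $p_2$, since $p_2\le\sP(\chi,\tilde g+h)$. Hence $\Pi_2e=0$.

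It follows that $\zeta=\Pi_2\G h+R\zeta$ and
\[
0\le\mathfrak m[e]=\E(R\zeta,e)=\E(R\zeta,R\G h)-\|R\zeta\|^2 .
\]
So $\|R\zeta\|\le\omega\|h\|_{L^2}$, which means
\begin{equation}\label{eq:linear}
\Big|\mathfrak m[z]-\int h\,\Pi_2z\Big|\le\omega\|h\|_{L^2}\|z\| .
\end{equation}

First take $\tilde g=g_2-b$ and $h=b$. With \eqref{eq:positive} this gives $\|\Pi_2z\|_{L^1}\le\pi[z]+C\omega\|z\|$. Interpolating between $L^1$ and $L^q$, we obtain
\[
\|\Pi_2z\|_{L^2}\le\tfrac\eps2\|z\|+C_\eps\big(\pi[z]+C\omega\|z\|\big).
\]
Now apply \eqref{eq:linear} with $\tilde g=g_1$ and $h=g-g_1$, and choose $\omega$ so that $(1+CC_\eps)\omega\le\eps/2$.
\end{proof}

\section{The Length of Discrete Trajectories}\label{s:length}

Fix any solution of the incremental scheme. Put $U^i=U(s_i)$ and
\[
y^i=u^i-U^i,\qquad w^i=\psi+\sw u^i,\qquad g^i=\K y^i,\qquad \chi^i=\psi+\sw U^i-\B y^i .
\]
By (A2),
\begin{equation}\label{eq:pressure}
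p^i=\sP(\chi^i,g^i).
\end{equation}
Since $p^i[w^i]=0\le p^i[w^n]$ for all $i$ and $n$, Definition~\ref{d:eq} and \eqref{eq:scheme} give
\begin{equation}\label{eq:two}
a(y^i,\Delta u^i)\le-j(p^i,\Delta u^i),\qquad -a(y^r,u^n-u^r)\le j(p^r,u^n-u^r).
\end{equation}

A \emph{window} is an interval of indices $J=[r,r']$, and $\sum_J$ denotes summation over $r<i\le r'$. Two windows are \emph{non-overlapping} if they share at most an endpoint. We measure the length, the forcing and the size of the motion in $J$ by
\begin{gather*}
L(J)=\sum_J\|\Delta u^i\|,\qquad \vartheta(J)=\sum_J\big(\|\Delta U^i\|+\|\Delta\chi^i\|\big),\\
\rho(J)=\max_{i,n\in J}\|u^i-u^n\|+\vartheta(J).
\end{gather*}
The function $\rho$ is monotone, and subadditive on adjacent windows. The aim of this section is the following estimate. It needs no assumption on the size of $\B$.

\begin{theorem}\label{th:length}
$L(J)\aleq\rho(J)$ for every window $J$.
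\end{theorem}

\subsection{A localized energy inequality}
For a window $J$ with left endpoint $r$, define
\begin{gather*}
G_J=\max_{i\in J}g^i+\rho(J),\qquad \up^i_J=\sP(\chi^i,G_J),\\
\kappa(J)=\min_{i\in J}\kappa(\up_J^i),\qquad
\gamma(J)=\|G_J-g^r\|_{L^2}+\rho(J).
\end{gather*}
The maximum is taken pointwise on $X$. By Lemma~\ref{la:comparison}, if $i\in J\subset J_0$, then
\[
0\le\up^i_{J_0}\le\up^i_J\le p^i,\qquad \kappa(J_0)\le\kappa(J).
\]
The dissipation in $J$ above the envelope of $J_0\supset J$ is
\[
S_{J_0}(J)=\sum_J\Big(j(p^i-\up^i_{J_0},\Delta u^i)+\|\Delta u^i\|^2\Big)+\rho(J_0)\vartheta(J).
\]
We write $S(J)=S_J(J)$. The quantity $S_{J_0}(J)$ is additive in $J$ and increasing in $J_0$. Therefore
\begin{equation}\label{eq:super}
\sum_lS(J_l)\le S(J)\qquad\text{for non-overlapping windows }J_l\subset J .
\end{equation}

\begin{lemma}\label{la:energy}
Let $J$ have left endpoint $r$, let $n,m\in J$, and put $d^i=u^i-u^r$.
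\begin{enumerate}[$(a)$]
\item For any $\pi^i\in\cP$, $i\in J$,
\[
j(\pi^m,d^n)\le\sum_{[r,n]}j(\pi^i,\Delta u^i)+C\rho(J)\sum_J\|\Delta\pi^i\| .
\]
\item We have
\[
\tfrac12\|d^n\|^2+\sum_{[r,n]}\Big(j(p^i-\up_J^i,\Delta u^i)+\tfrac12\|\Delta u^i\|^2\Big)
\le j(p^r-\up^r_J,d^n)+C\rho(J)\vartheta(J).
\]
\item $S(J)\aleq\gamma(J)\rho(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ By the triangle inequality for the seminorm $j(\pi^i,\cdot)$,
\[
j(\pi^i,d^i)-j(\pi^{i-1},d^{i-1})\le j(\pi^i,\Delta u^i)+M\|\Delta\pi^i\|\|d^{i-1}\| .
\]
Sum over $r<i\le n$. Replacing $\pi^n$ by $\pi^m$ costs at most $M\|\pi^n-\pi^m\|\rho(J)$.

$(b)$ We have
\[
\tfrac12\|d^n\|^2+\tfrac12\sum_{[r,n]}\|\Delta u^i\|^2=\sum_{[r,n]}a(d^i,\Delta u^i),
\]
and $d^i=y^i-y^r+U^i-U^r$. Summation by parts gives
\[
\sum_{[r,n]}a(U^i-U^r,\Delta u^i)=\sum_{[r,n]}a(\Delta U^i,u^n-u^{i-1})\le\vartheta(J)\rho(J).
\]
Together with \eqref{eq:two}, this proves $(b)$ with $0$ in place of $\up_J$. Now add $(a)$ for $\pi^i=\up_J^i$ and $m=r$, noting that $\|\Delta\up^i_J\|\le\|\Delta\chi^i\|$ by \eqref{eq:lip}.

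$(c)$ Take for $n$ the right endpoint of $J$ in $(b)$, and use $\|p^r-\up^r_J\|\aleq\gamma(J)$.
\end{proof}

\begin{lemma}\label{la:key}
Let $J'\subset J\subset J_0$, where $J'$ and $J$ have the same left endpoint and $\rho(J_0)>0$. If $\kappa(J')\le\kappa(J_0)+\delta(\eps)$, then
\[
\rho(J)^2\le C\rho(J)\big(\gamma(J')+\eps\,\gamma(J)\big)+C_\eps\,\gamma(J)\frac{S_{J_0}(J)}{\rho(J_0)} .
\]
\end{lemma}

\begin{proof}
Put $b=\rho(J_0)/2$. If $\rho(J')>b$, then $\rho(J)\le2\gamma(J')$ and there is nothing to prove. So assume $\rho(J')\le b$. Then $G_{J'}\le G_{J_0}-b$.

Let $r$ be the left endpoint of $J$, let $n\in J$, and let $m\in J'$ attain the minimum in $\kappa(J')$. Then $\kappa(\up^m_{J'})\le\kappa(\up^m_{J_0})+\delta(\eps)$. Define
\[
\pi^i=b^{-1}\big(\sP(\chi^i,G_{J_0}-b)-\up^i_{J_0}\big).
\]
Lemma~\ref{la:comparison} and \eqref{eq:lip} give $0\le b\pi^i\le p^i-\up^i_{J_0}$ and $b\|\Delta\pi^i\|\le2\|\Delta\chi^i\|$. So by Lemma~\ref{la:energy}$(a)$,
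\[
j(\pi^m,d^n)\aleq\frac{S_{J_0}(J)}{\rho(J_0)}+\vartheta(J)\aleq\frac{S_{J_0}(J)}{\rho(J_0)} .
\]

Apply Proposition~\ref{pr:capacity} with $\chi=\chi^m$, the sources $G_{J'}\le G_J\le G_{J_0}$, and $z=|\sv d^n|$. Since $\|G_J-G_{J'}\|_{L^2}\le\gamma(J)$, it yields
\[
j(\up^m_{J'}-\up^m_J,d^n)\le\gamma(J)\Big(C\eps\rho(J)+C_\eps\frac{S_{J_0}(J)}{\rho(J_0)}\Big).
\]
By \eqref{eq:lip}, the functionals $\up^m_{J'}-\up^m_J$ and $p^r-\up^r_J$ differ in norm by at most $C\gamma(J')$.

We insert these bounds into Lemma~\ref{la:energy}$(b)$, with $n$ chosen to maximize $\|d^n\|$. Then $\rho(J)\le2\|d^n\|+\vartheta(J)$. The remaining terms are covered by $\rho(J)\vartheta(J)\le\gamma(J)S_{J_0}(J)/\rho(J_0)$.
\end{proof}

\subsection{Quadratic variation}
The function $G_J$ is a pointwise maximum over time, so a priori $\gamma(J)$ could be much larger than $\rho(J)$. To exclude this we use $q>2$. Let $Q(J)^2$ be the maximum of $\sum_l\rho(J_l)^2$ over all families of non-overlapping windows in $J$. Clearly $Q(J)\ge\rho(J)$.

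\begin{lemma}\label{la:chain}
$\gamma(J)\aleq\rho(J)^{1-2/q}\,Q(J)^{2/q}$.
\end{lemma}

\begin{proof}
This is Kolmogorov's chaining argument. Note that $\|g^i-g^n\|_{L^q}\le M\rho([i,n])$, so we may assume $\rho(J)>0$. Let $\delta_k=2^{-k}\rho(J)$ for $k\ge0$.

Starting from the left endpoint $n_0=r$, let $n_{l+1}$ be the first index in $J$ with $\rho([n_l,n_{l+1}])>\delta_k$, as long as there is one. This selects at most $2Q(J)^2/\delta_k^2$ indices. For $i\in J$ let $\iota_k(i)$ be the last selected index not exceeding $i$. Then $\iota_0(i)=r$ and $\|g^i-g^{\iota_k(i)}\|_{L^q}\le M\delta_k$.

The maps $\iota_k$ are monotone. Hence the pair $(\iota_k(i),\iota_{k+1}(i))$ takes at most $10\,Q(J)^2/\delta_k^2$ values. Bounding a maximum by an $\ell^q$ sum, we find
\[
\Big\|\max_{i\in J}|g^i-g^r|\Big\|_{L^q}
\le\sum_k\Big\|\max_{i\in J}|g^{\iota_{k+1}(i)}-g^{\iota_k(i)}|\Big\|_{L^q}
\aleq\sum_k\delta_k\Big(\frac{Q(J)}{\delta_k}\Big)^{2/q}.
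\]
The series is geometric because $q>2$.
\end{proof}

\begin{proposition}\label{pr:quadratic}
Every window satisfies $\gamma(J)\aleq\rho(J)$, $Q(J)\aleq\rho(J)$ and $S(J)\aleq\rho(J)^2$.
\end{proposition}

\begin{proof}
\underline{Step 1: $\rho(J)^2\aleq S(J)$.} Note that $S(J)>0$ whenever $\rho(J)>0$. Let $A>0$ be a constant to be fixed. Among the finitely many windows with $\rho>0$, let $J$ maximize
\[
e^{A\kappa(J)}\,\frac{\rho(J)^2}{S(J)} .
\]
Since $0\le\kappa\le1$, it is enough to prove the claim for this $J$. Write $\rho=\rho(J)$. By maximality, every $J'\subset J$ satisfies
\begin{equation}\label{eq:extremal}
e^{A(\kappa(J')-\kappa(J))}\rho(J')^2\le\rho^2\,\frac{S(J')}{S(J)} .
\end{equation}
The exponential is at least $1$, so \eqref{eq:super} gives $Q(J)\le\rho$. By Lemma~\ref{la:chain},
\begin{equation}\label{eq:gamma}
\gamma(J')\le C\rho(J')^{1-2/q}\rho^{2/q}\qquad\text{for all }J'\subset J,
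\end{equation}
with $C$ independent of $A$.

Let $c,\eps\in(0,1/2)$ be small, and take $A=2\log(1/c)/\delta(\eps)$. If some one-step window in $J$ has size at least $c\rho$, then $S(J)\ge c^2\rho^2/2$ by the definition of $S$, and we are done.

Otherwise there is an initial window $J'\subset J$ with $c\rho\le\rho(J')\le2c\rho$. By \eqref{eq:extremal}, $e^{A(\kappa(J')-\kappa(J))}\le c^{-2}$, that is, $\kappa(J')\le\kappa(J)+\delta(\eps)$. Lemma~\ref{la:key} with $J_0=J$, together with \eqref{eq:gamma}, gives
\[
\rho^2\le C\big(c^{1-2/q}+\eps\big)\rho^2+C_\eps S(J).
\]
Here $C$ does not depend on $c$, $\eps$ or $A$. We fix $c$ and $\eps$ so that the first term can be absorbed. This also fixes $A$.

\underline{Step 2: conclusion.} Let $J$ be any window. Step 1, \eqref{eq:super} and Lemma~\ref{la:energy}$(c)$ give
\[
Q(J)^2\aleq S(J)\aleq\gamma(J)\rho(J).
\]
Then Lemma~\ref{la:chain} gives $\gamma(J)\aleq\rho(J)^{1-1/q}\gamma(J)^{1/q}$. Hence $\gamma(J)\aleq\rho(J)$, and the other two bounds follow.
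\end{proof}

\subsection{Induction on the capacity}
By Proposition~\ref{pr:quadratic}, we can fix $\eps$ in Lemma~\ref{la:key} so that the term containing it is absorbed. Thus there is a constant $\delta_*>0$ such that, for windows as in that lemma,
\begin{equation}\label{eq:stability}
\kappa(J')\le\kappa(J_0)+\delta_*\quad\Longrightarrow\quad
\rho(J)\aleq\rho(J')+\frac{S_{J_0}(J)}{\rho(J_0)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:length}]
We show by downward induction on the integer $m\ge-1$ that
\[
L(J)\le C_m\,\rho(J)\qquad\text{whenever }\kappa(J)>m\delta_* .
\]
The statement is empty if $m\delta_*\ge1$, and for $m=-1$ it is the theorem. Assume it for $m+1$. Let $\kappa(J_0)>m\delta_*$. We may assume $\rho(J_0)>0$.

\underline{Step 1: stopping times.} Split $J_0$ into consecutive windows $J_l=[n_{l-1},n_l]$, $l\ge1$. Here $n_l$ is the first index after $n_{l-1}$ for which $\kappa([n_{l-1},n_l])\le(m+1)\delta_*$. If there is none, $n_l$ is the right endpoint of $J_0$. Put
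\[
\rho_l=\rho(J_l),\qquad \tau_l=S_{J_0}(J_l)/\rho(J_0).
\]
By Proposition~\ref{pr:quadratic}, $\sum_l\tau_l\aleq\rho(J_0)$.

If we remove the last step from $J_l$, what remains is either a single index or a window covered by the induction hypothesis. Hence $L(J_l)\le(C_{m+1}+1)\rho_l$. It remains to prove
\begin{equation}\label{eq:goal}
\sum_l\rho_l\aleq\rho(J_0).
\end{equation}

\underline{Step 2: summation.} Let $l<l'$. Then $\kappa(J_l)\le\kappa(J_0)+\delta_*$, so \eqref{eq:stability} applies with $J'=J_l$ and $J=J_l\cup\dots\cup J_{l'}$. Combined with $Q(J)\aleq\rho(J)$, it gives
\begin{equation}\label{eq:sequence}
\Big(\sum_{i=l}^{l'}\rho_i^2\Big)^{1/2}\le C_*\Big(\rho_l+\sum_{i=l}^{l'}\tau_i\Big).
\end{equation}

Let $n=\lceil4C_*^2\rceil$. Group the indices $l$ into consecutive blocks of $n$, of which the last may be shorter. Let $B_k$ and $T_k$ be the sums of $\rho_l$ and of $\tau_l$ over the $k$-th block. If this block is not the last, it contains an index $l$ with $\rho_l\le B_k/n$. Apply \eqref{eq:sequence} from this $l$ to the end of the next block. By the Cauchy--Schwarz inequality,
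\[
B_{k+1}\le\sqrt n\,C_*\Big(\frac{B_k}n+T_k+T_{k+1}\Big)\le\frac{B_k}2+\sqrt n\,C_*(T_k+T_{k+1}).
\]
Summing over $k$, and using $B_1\le n\rho(J_0)$, we obtain \eqref{eq:goal}.
\end{proof}

\section{Proof of Existence, Theorem~\ref{th:abstract}}\label{s:existence}

\subsection{Compactness of the pressures}
For order $1/2$, the theorem of \cite{ARS} makes bounded sets of nonnegative distributions compact in $H^{-1/2,r}$ for $r<2$. We need $r=2$. This holds for the pressures because they also solve an obstacle problem.

Let $\alpha$ be the Hausdorff measure of noncompactness. For a bounded subset $Y$ of a Hilbert space, $\alpha(Y)$ equals the supremum of $\limsup_k\langle y_k,\varphi_k\rangle$ over all sequences $y_k\in Y$ and $\varphi_k\rightharpoonup0$ with $\|\varphi_k\|\le1$. From now on we require $M\beta_0\le1/4$.

\begin{lemma}\label{la:compact}
Consider a bounded family of quadruples $(y,p,\bar p,U)\in V\times\cP\times\cP\times V$, with $U$ ranging in a compact set, such that
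\[
p=\sP(\psi+\sw U-\B y,\K y),\qquad |a(y,\varphi)-p[\sw\varphi]|\le j(\bar p,\varphi)\quad\text{for all }\varphi\in V .
\]
Let $Y$, $P$, $\bar P$ be the sets of first, second and third components. Then
\[
\alpha(Y)\le M\big(\alpha(P)+\alpha(\bar P)\big),\qquad\alpha(P)\le\tfrac13\alpha(\bar P).
\]
In particular, a bounded set of equilibria for loads in a compact set is relatively compact in $V\times\F^*$.
\end{lemma}

\begin{proof}
If $\varphi_k\rightharpoonup0$ in $V$, then $\sw\varphi_k\rightharpoonup0$ and $|\sv\varphi_k|\rightharpoonup0$ in $\F$. This gives the first inequality. Since $\G\K$ is compact, \eqref{eq:lip} gives $\alpha(P)\le\beta_0\alpha(Y)$, and the second inequality follows. For equilibria we take $y=u-U$ and $\bar p=p$. Then $\alpha(P)=0$, and hence $\alpha(Y)=0$.
\end{proof}

\subsection{The incremental scheme and its limit}

\begin{proof}[Proof of Theorem~\ref{th:abstract}]
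\underline{Part $(a)$.} Suppose $u^{i-1}$ is known. For $\bar p\in\cP$, let $u$ minimize the strictly convex functional
\[
\tfrac12\|u-U^i\|^2+j(\bar p,u-u^{i-1})\qquad\text{subject to }\psi+\sw u\in\F_+ .
\]
Put $y=u-U^i$. Since $u^{i-1}$ is admissible, $\|y\|\le\|u^{i-1}-U^i\|$.

By (A1) we have $\sw V-\F_+=\F$, so the constraint has a Lagrange multiplier. That is, there is $p\in\cP$ with $p[\psi+\sw u]=0$ such that $t=a(y,\cdot)-p[\sw\,\cdot]$ satisfies
\[
|t[\varphi]|\le j(\bar p,\varphi),\qquad t[u-u^{i-1}]=-j(\bar p,u-u^{i-1}).
\]
By (A2), $p$ is a bounded linear function of $y$. So $\bar p\mapsto p$ is a well-defined map of $\cP$ into a bounded subset of $\cP$.

This map is continuous. Indeed, adding the variational inequalities of two minimizers gives $\|u_1-u_2\|^2\le C'\|\bar p_1-\bar p_2\|$, where $C'$ depends only on $M$ and $\|u^{i-1}-U^i\|$. By Lemma~\ref{la:compact}, the map reduces $\alpha$ by a factor $1/3$. Darbo's theorem \cite{BG} states that a continuous self-map of a nonempty closed bounded convex set which reduces $\alpha$ by a factor less than $1$ has a fixed point. We apply it on the intersection of $\cP$ with a large ball. The fixed point solves \eqref{eq:scheme}.

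\underline{Part $(b)$.} By \eqref{eq:two}, $a(y^i,y^i-y^{i-1}+\Delta U^i)\le0$. Hence $\|y^i\|\le\|y^{i-1}\|+\|\Delta U^i\|$, and so $\|y^i\|\le\|y^0\|+\Var U$. For the full window $J=[0,I]$ we also have
\[
\vartheta(J)\le C\Var U+\beta_0L(J).
\]
Theorem~\ref{th:length} gives $L(J)\le C\big(\|y^0\|+\Var U+\beta_0L(J)\big)$. We choose $\beta_0$ so that $C\beta_0\le1/2$.

\underline{Part $(c)$.} Take solutions of the scheme for a sequence of partitions, indexed by $k$, whose mesh tends to zero. For each of them define the nodes
\[
\sigma_i=\frac{s_i+L([0,i])}{T+L([0,I])}\in[0,1].
\]
Let $s_k$ and $\hat u_k$ be the piecewise affine functions with values $s_i$ and $u^i$ at these nodes. By $(b)$ they are uniformly Lipschitz. By Lemma~\ref{la:compact}, the $\hat u_k$ take values in a fixed compact subset of $V$. Along a subsequence, $s_k\to s$ and $\hat u_k\to\hat u$ uniformly, $\partial_\sigma\hat u_k\rightharpoonup\partial_\sigma\hat u$ in $L^2(0,1;V)$, and the sets of nodes converge in the Hausdorff distance to a compact set $E$ that contains $0$ and $1$.

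On each component $(b,b')$ of $[0,1]\setminus E$, the function $s$ is constant and $\hat u$ is affine. By (A2), the forces $p$ and $t$ of an equilibrium are bounded linear functions of $u-U$. The conditions of Definition~\ref{d:eq} are closed under strong convergence. So for $\sigma\in E$, $\hat u(\sigma)$ is an equilibrium for $\ell(s(\sigma))$. Denote its forces by $p(\sigma)$ and $t(\sigma)$.

Let $\sigma^+=\min(E\cap[\sigma,1])$ and $\sigma^-=\max(E\cap[0,\sigma])$. Define $(p_k,t_k)=(p^i,t^i)$ on $(\sigma_{i-1},\sigma_i]$. For all but countably many $\sigma$, the first node at or after $\sigma$ converges to $\sigma^+$. Therefore $(p_k,t_k)(\sigma)\to(p,t)(\sigma^+)$ strongly and boundedly, for a.e.\ $\sigma$. By \eqref{eq:scheme},
\[
\int_0^1t_k[\partial_\sigma\hat u_k]+j(p_k,\partial_\sigma\hat u_k)\,d\sigma=0 .
\]
Replacing $(p_k,t_k)$ by its limit changes this integral by $o(1)$. The resulting functional is convex and continuous in the velocity. Weak lower semicontinuity then gives
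\[
\int_0^1t(\sigma^+)[\partial_\sigma\hat u]+j(p(\sigma^+),\partial_\sigma\hat u)\,d\sigma\le0 .
\]
The integrand is nonnegative, so it vanishes a.e.

Finally put $u(\sigma)=\hat u(\sigma^-)$, and extend $p$ and $t$ from $E$ in the same way. These maps are right-continuous and of bounded variation. They satisfy Definition~\ref{d:ev}(i), because $s(\sigma^-)=s(\sigma)$. Moreover
\[
du=\mathbf 1_E\,\partial_\sigma\hat u\,d\sigma+\sum_{(b,b')}\big(\hat u(b')-\hat u(b)\big)\delta_{b'} .
\]
We have $\sigma^+=\sigma$ on $E$ and $\sigma^+=b'$ on $(b,b')$. So the vanishing of the integrand is exactly Definition~\ref{d:ev}(ii). The bound on $\Var u$ follows from $(b)$ by lower semicontinuity.
\end{proof}

\section{Application to Elasticity}\label{s:elasticity}

It remains to verify (F), (A1) and (A2) in the setting of Section~\ref{s:prelim}. In this section the constants depend on the geometry, the reference moduli and $f$. We use the following standard description of the Neumann-to-Dirichlet map.

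\begin{lemma}\label{la:symbol}
Let $\Omega$ be one of the bodies, with outer normal $n$ and smooth isotropic moduli. There is a properly supported pseudodifferential operator $\mathcal N$ of order $-1$ on $\Gamma$ with the following property. If $y\in H^1(\Omega)$ solves the homogeneous Lam\'e system and has traction $\theta$ on $\Gamma$, then
\[
\|\eta\theta\|_{H^{-1/2}}+\|\eta y-\mathcal N(\eta\theta)\|_{H^{3/2}(\Gamma_2)}\aleq\|y\|_{H^1(\Omega)} .
\]
The normal component of the principal symbol of $\mathcal N$ is
\begin{equation}\label{eq:symbol}
\theta\longmapsto\frac{\lambda+2\mu}{2\mu(\lambda+\mu)}\,\frac{n\cdot\theta}{|\xi|}+\frac{i}{2(\lambda+\mu)}\,\frac{\xi\cdot\theta}{|\xi|^2}.
\end{equation}
The same holds for the Stokes system, with $\lambda=\infty$ in \eqref{eq:symbol} and with the $L^2$ norm of the Stokes pressure added on the right.
\end{lemma}

Indeed, $\eta y$ solves a traction problem in a smooth subdomain, with body force in $L^2$ and with traction $\eta\theta$ up to a term in $H^{1/2}$. In the Stokes case its divergence is in $H^1$. These errors produce displacements in $H^2$ by \cite{ADN}. The boundary solution operator is pseudodifferential, see \cite{HW,NU}. Its principal symbol is that of the half-space problem with frozen moduli, and \eqref{eq:symbol} is the Boussinesq--Cerruti solution in Fourier variables.

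\begin{proof}[Proof of Theorem~\ref{th:two}]
\underline{Step 1: the space $\F$.} Let $c$ be the sum of the two coefficients $(\lambda_\pm+2\mu_\pm)/(2\mu_\pm(\lambda_\pm+\mu_\pm))$. We give $\F$ the equivalent Hilbert norm
\[
\E(z,z)=\int_{\Gamma_2}z^2+c_N\iint_{\Gamma_2\times\Gamma_2}\frac{|z(x)-z(x')|^2}{\sqrt{c(x)c(x')}\,|x-x'|^N}.
\]
Then (F) holds with $q=2N/(N-1)$, by the Sobolev and Rellich theorems. Near $\overline\Gamma_1$ the operator $\Lambda$ is pseudodifferential of order $1$. We choose the dimensional constant $c_N$ so that its principal symbol is $|\xi|/c$.

For $z\in\F$, the trace theorem gives $\varphi_z\in V$ that vanishes in $\Omega_-$ and has trace $\eta z\nu$ on $\partial\Omega_+$. Then $\sv\varphi_z=0$ and $\sw\varphi_z=\eta^2z$. This proves (A1).

\underline{Step 2: the tensor $\mathbb C_0$.} Let $a_0$ be its energy form, and let
\[
V_0=\{y\in V:\ a_0(y,\varphi)=0\text{ for all }\varphi\in V\text{ with }\eta\jump\varphi=0\}.
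\]
Every $y\in V_0$ solves the homogeneous Lam\'e system in $\Omega_\pm$. The tractions of $y_+$ and $y_-$ on $\Gamma$ are opposite, say $\theta$ and $-\theta$. The outer normals are $-\nu$ and $\nu$. By Lemma~\ref{la:symbol}, up to an error in $H^{3/2}$, the function $\sw y$ is obtained from $\eta\theta$ by an operator with principal symbol
\[
\theta\longmapsto c\,\frac{\nu\cdot\theta}{|\xi|}-\frac i2\Big(\frac1{\lambda_++\mu_+}-\frac1{\lambda_-+\mu_-}\Big)\frac{\xi\cdot\theta}{|\xi|^2}.
\]
The second term vanishes by \eqref{eq:dundurs}. Composing with $\Lambda$, we see that
\[
\K_0y:=\Lambda\sw y-\eta\,\theta\cdot\nu
\]
belongs to $H^{1/2}$ near $\overline\Gamma_1$, with norm $\aleq\|y\|$. We restrict it to $\Gamma_1$, extend it by zero to $X$, and set $\K_0=0$ on $V_0^\perp$. This defines a bounded linear map $\K_0:V\to L^q$.

Let $(y,p)$ be as in (A2). Then $y\in V_0$. Testing with $\varphi_z$ gives
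\[
(\eta\,\theta\cdot\nu)[z]=p[\eta^2z]=p[z]\qquad\text{for all }z\in\F .
\]
So (A2) holds with $\K=\K_0$ and $\B=0$. Theorem~\ref{th:abstract} applies whatever the size of $f$.

\underline{Step 3: nearby tensors.} Let $a$ be the form of $\mathbb C$. For $y\in V$ define $y_0\in V$ by $a_0(y_0,\cdot)=a(y,\cdot)$. Then $\|y_0-y\|\aleq\eps_*\|y\|$. If $(y,p)$ satisfies the hypothesis of (A2) for $a$, then $(y_0,p)$ satisfies it for $a_0$. Hence (A2) holds with
\begin{equation}\label{eq:perturb}
\K y=\K_0y_0,\qquad \B y=\sw(y_0-y).
\end{equation}
For small $\eps_*$ the number $M$ can be chosen uniformly, and $\|\B\|\le\beta_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Choose $\eta$ so that it vanishes on an open piece of $\Gamma$. Define $\E$ as above, with $c=1/(2\mu)$. Then (F) and (A1) hold as before. For $\lambda\ge1$ write
\[
a(y,\varphi)=a_\mu(y,\varphi)+\lambda\int\dv y\,\dv\varphi,\qquad a_\mu(y,\varphi)=2\mu\int e(y):e(\varphi).
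\]
The norm $\|\cdot\|$ of $a$ controls the $H^1$ norm, uniformly in $\lambda$.

Let $W=\{\varphi\in V:\eta\varphi=0\text{ on }\Gamma\}$. The divergence maps $W$ onto $L^2(\Omega_+)$. Indeed, $H^1_0$ gives all functions of mean zero, and $W$ contains a field with nonzero flux.

For $y\in V$ let $y_0$ be its $a_\mu$-orthogonal projection onto the divergence-free fields in $V$. By the surjectivity just noted,
\[
\|y-y_0\|_{H^1}\aleq\|\dv y\|_{L^2}\le\lambda^{-1/2}\|y\|,
\]
and there is a unique $\varpi\in L^2$ with
\[
a(y,\varphi)=a_\mu(y_0,\varphi)-\int\varpi\dv\varphi\qquad\text{for all }\varphi\in V .
\]
If $y$ is $a$-orthogonal to $W$, then $(y_0,\varpi)$ solves the Stokes system and has the same traction as $y$. Testing with $\varphi\in W$ gives $\|\varpi\|_{L^2}\aleq\|y_0\|_{H^1}$.

We can therefore repeat Step 2 of the previous proof for $y_0$, using the Stokes case of Lemma~\ref{la:symbol}. The second term of \eqref{eq:symbol} is absent in that case. We obtain (A2) in the form \eqref{eq:perturb}, with $\K$ extended by zero on $W$. Here $\|\K\|\aleq1$ and $\|\B\|\aleq\lambda^{-1/2}$. Theorem~\ref{th:abstract} applies for all large $\lambda$.
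\end{proof}

\section*{Remarks and open questions}

\begin{itemize}
\item Theorem~\ref{th:abstract}$(b)$ holds for every solution of the implicit scheme. So however the solutions of the individual steps are selected, the reparametrized interpolants converge strongly in the energy space along a subsequence.

\item The comparison principle is used only for the scalar normal problem. Nothing of this kind is required of the Lam\'e system or of the tangential variables.

\item Assumption (F) holds for the spaces $H^{s,2}_{00}(\Omega)$ of \cite{ARS}, with $s\in(0,1]$ and $\Omega$ any bounded open set. So Theorem~\ref{th:abstract} also covers evolutionary quasi-variational inequalities of other fractional orders.

\item The numbers $\eps_*$ and $\lambda_0$ depend on $f$ and on the geometry. We do not obtain existence for all $f$ when the materials are fixed and \eqref{eq:dundurs} fails. In that case the source of the obstacle problem contains $\dv v\in H^{-1/2}$, and the pointwise maximum that defines $G_J$ is not available. Can this case be treated as well?

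\item We make no claim about uniqueness, or about which jumps are selected by vanishing inertia.
\end{itemize}

\end{document}
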